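\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\ent}{Ent}
\newcommand{\La}{\Lambda}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\TT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\RR}{\mathcal R}
\newcommand{\B}{\mathsf B}
\newcommand{\E}{\mathbb E}

\begin{document}

\title{Logarithmic Sobolev Inequality\\ for\\ Driven Exclusion Dynamics: steady states far from equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a logarithmic Sobolev inequality, with constant of the optimal order $L^2$, for the steady state of the weakly asymmetric exclusion process in a box of side $L$ in contact with reservoirs. The dimension, the reservoir densities in $(0,1)$ and the strength of the field are arbitrary, and the field may be any gradient or divergence-free one. In general the steady state is neither reversible nor explicit. We show that it nevertheless satisfies the same volume-independent entropy inequality as a product measure.
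\end{abstract}

\section{Introduction}

The weakly asymmetric exclusion process with reservoirs is the basic microscopic model of a diffusive system that carries a current. Particles move in a box $\La\subset\mathbb Z^d$ of side $L$, with at most one particle per site. An external field biases their jumps by an amount of order $1/L$. Particles are conserved in the bulk, and are created and destroyed by reservoirs at the boundary. The process has a unique invariant measure $\pi$, called the steady state.

Conservative dynamics are expected to relax in a time of order $L^2$. A strong form of this statement is the logarithmic Sobolev inequality
\begin{equation}\label{ls}
\ent_\pi(f)\le CL^2\,\EE(\sqrt f),
\end{equation}
where $\EE$ is the Dirichlet form. For systems in equilibrium, following the work of Lu and Yau \cite{LY}, this was proved for exclusion and Kawasaki dynamics in \cite{Y,CMR}. Dai Pra and Posta \cite{DP1,DP2} proved it for zero-range dynamics, where the interaction is not assumed to be small. All these proofs use detailed balance and a formula for the invariant measure. The formula identifies the conditional measures in smaller boxes, and this makes an induction on the volume possible.

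Both tools are lost when a current flows. The steady state has long-range correlations \cite{Sp,DELO}, and no formula for it is known outside special solvable cases. For strong fields its large deviation functional is not even differentiable, a phenomenon called a Lagrangian phase transition \cite{B1,B2}.

The functional inequalities available out of equilibrium do not reach this situation. For the symmetric process with reservoirs, \cite{GJMM} uses a logarithmic Sobolev inequality for product reference measures. The entropy inequalities of \cite{HS} require negative dependence, which a field can destroy. Mixing times of open one-dimensional exclusion processes are obtained by coupling in \cite{GNS}. Logarithmic Sobolev inequalities for non-explicit steady states are proved in \cite{MW} for certain diffusions in $\mathbb R^n$, and in \cite{Lu} for weakly anharmonic oscillator chains.

In this paper we prove \eqref{ls} for the steady state itself, in every dimension, with no smallness assumption on the field or on the difference between the reservoirs. The conductances may vary arbitrarily from bond to bond between two positive constants. To our knowledge the result is new even for a constant field in one dimension. We deduce it from a stronger statement: $\pi$ satisfies a logarithmic Sobolev inequality for single-site flips, with a constant independent of $L$.

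The proof uses no induction on the volume. Its starting point is that the entropy production of the whole system is controlled by a quantity dissipated along the path of a second class particle. Section 2 contains the model and the result, and Section 3 reduces the result to a sequence of propositions. These are proved in Sections 4 to 8.

\section{Notations and main result}

We write $\mu[f]=\int f\,d\mu$, $\mu[f;A]=\int_Af\,d\mu$ and $\ent_\mu(f)=\mu[f\log f]-\mu[f]\log\mu[f]$. Let $\La=\{1,\dots,L\}^d$ and $\Omega=\{0,1\}^\La$. For $\eta\in\Omega$, we obtain $\eta^x$ by flipping the value at $x$, and $\eta^{ab}$ by exchanging the values at $a$ and $b$.

Fix $K\ge1$. Let $\sim$ be the adjacency relation of a graph on $\La$ that contains all nearest neighbor bonds and has degrees at most $K$. This allows, for instance, periodic boundary conditions in some directions. We are given jump rates $p(a,b)$ for $a\sim b$, and reservoir rates $\alpha_a,\beta_a\ge0$. The dynamics consists of the following \emph{moves} $e:\Omega\to\Omega$, with rates $c_e$.
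\begin{itemize}
\item The jump $e=(a,b)$ has rate $p(a,b)$. Here $e\eta=\eta^{ab}$ if $(\eta_a,\eta_b)=(1,0)$, and $e\eta=\eta$ otherwise.
\item The two reservoir moves at $a$ set $\eta_a$ equal to $1$ and to $0$. Their rates are $\alpha_a$ and $\beta_a$.
\end{itemize}
We write $x\in e$ if $x$ is one of the sites involved in $e$. The generator and the semigroup are
\[
\LL f(\eta)=\sum_ec_e\,[f(e\eta)-f(\eta)],\qquad P_t=e^{t\LL}.
\]

We make three assumptions. The first is the weak asymmetry.

\begin{condition}[W]
For $x\sim y$, \ $K^{-1}\le p(x,y)\le K$ \ and \ $|p(x,y)-p(y,x)|\le K/L$.
\end{condition}

The second keeps the reservoir densities away from $0$ and $1$, and requires one face of the box to be open. Slow reservoirs are allowed.

\begin{condition}[R]
For all $x$, \ $K^{-1}\alpha_x\le\beta_x\le K\alpha_x$. If $x_1=1$, then $\alpha_x\ge1/(KL)$.
\end{condition}

The third says that, away from the reservoirs, the jumps preserve some product measure. That measure need not match the reservoirs.

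\begin{condition}[P]
There are $m_x\in[K^{-1},K]$ such that each bond $x\sim y$ satisfies $m_x=m_y$ or $m_xp(x,y)=m_yp(y,x)$, and such that, for all $x$,
\[
v_x:=\sum_{y\sim x}\Big(\frac{m_y}{m_x}\,p(y,x)-p(x,y)\Big)\qquad\text{satisfies}\qquad|v_x|\le K\alpha_x .
\]
\end{condition}

After enlarging $K$, Condition (P) holds in the following cases, where $\kappa_{xy}=\kappa_{yx}$ are arbitrary conductances.
\begin{itemize}
\item \emph{Gradient fields:} $p(x,y)=\kappa_{xy}e^{H_y-H_x}$ with $H$ bounded. Take $m=e^{2H}$. This includes the standard model with constant field, $H_x=E x_1/L$, for every $E\in\mathbb R$. In dimension one it includes all nearest neighbor rates satisfying (W).
\item \emph{Divergence-free fields:} $p(x,y)=\kappa_{xy}+j_{xy}/L$ with $j$ bounded and antisymmetric, and $\sum_yj_{xy}=0$ wherever $\alpha_x<1/(KL)$. Take $m\equiv1$.
\end{itemize}

The process is irreducible. Let $\pi$ be its invariant measure, and define
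\[
\EE(u)=-\pi[u\LL u]=\frac12\sum_ec_e\,\pi\big[(u(e\eta)-u(\eta))^2\big],\qquad
\GG(u)=\sum_{x\in\La}\pi\big[(u(\eta^x)-u(\eta))^2\big].
\]

\begin{theorem}\label{main}
Assume (W), (R) and (P). There is a constant $C$, depending only on $d$ and $K$, such that for every $L\ge2$ and every $f:\Omega\to[0,\infty)$
\begin{equation}\label{glauber}
\ent_\pi(f)\le C\,\GG(\sqrt f)
\end{equation}
and
\begin{equation}\label{kawasaki}
\ent_\pi(f)\le CL^2\,\EE(\sqrt f).
\end{equation}
\end{theorem}

\begin{corollary}\label{cons}
Under the same assumptions, with $C=C(d,K)$:
\begin{enumerate}
\item $\mathrm{Var}_\pi(u)\le CL^2\EE(u)$ for every $u$, and $P_t$ is a contraction from $L^2(\pi)$ to $L^4(\pi)$ for $t\ge CL^2$;
\item for every initial law $\mu$, the relative entropy satisfies $H(\mu P_t|\pi)\le e^{-t/(CL^2)}H(\mu|\pi)$;
\item if $|g(\eta^x)-g(\eta)|\le b_x$ for all $\eta$ and $x$, then $\pi[e^{g-\pi[g]}]\le\exp\big(C\sum_xb_x^2\big)$.
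\end{enumerate}
\end{corollary}

The first two items follow from \eqref{kawasaki} by \cite[Lemma 3.1, Theorems 3.5 and 3.6]{DS1}, which cover non-reversible chains. For the third, Proposition \ref{preg} below gives $\GG(e^{\lambda g/2})\le C\lambda^2\sum_xb_x^2\,\pi[e^{\lambda g}]$, and Herbst's argument applies to \eqref{glauber}. In particular, stationary density fluctuations have Gaussian tail bounds on the central limit scale in every dimension.

\begin{remark}
The order $L^2$ is optimal. Suppose that the cube $[L/4,3L/4]^d$ contains no reservoirs and meets only nearest neighbor bonds. Let $\varphi$ be Lipschitz, supported in $[1/4,3/4]^d$ and equal to $1$ on $[1/3,2/3]^d$. Let $f$ be the density proportional to $\exp(\lambda\sum_x\varphi(x/L)\eta_x)$, with $\lambda$ a large constant. Then $\EE(\sqrt f)\le CL^{d-2}$. By Proposition \ref{preg} and the chain rule for entropy, each site where $\varphi=1$ contributes at least a positive constant to $\ent_\pi(f)$. Hence $\ent_\pi(f)\ge cL^d$.
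\end{remark}

Condition (P) is used only to prove Proposition \ref{preg}. We do not know whether it can be removed when $d\ge2$.

\section{Outline of the proof}

From now on $C$ and $c$ are positive constants that may change from line to line. They depend only on $d$, $K$, and the parameters $R$, $A$ when these appear in a statement. By continuity and homogeneity we assume $f>0$ and $\pi[f]=1$.

We first describe the second class particle. A \emph{marked configuration} is a pair $(\eta,x)\in\Omega\times\La$, which stands for the two configurations $\eta$ and $\eta^x$. After a move $e$, these differ in at most one site. We set $e(\eta,x)=(e\eta,x')$ if they differ at $x'$, and $e(\eta,x)=\dagger$ if they coincide. Functions of marked configurations vanish at $\dagger$ unless stated otherwise. The map $\tau_{ab}$ exchanges the sites $a$ and $b$, together with the mark if it sits on one of them. The following rules are checked directly.
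\begin{itemize}
\item[(M1)] If $x\notin e$, the mark stays at $x$. Both reservoir moves at $x$ kill it. For each $y\sim x$, exactly one of the jumps $(x,y)$, $(y,x)$ takes it to $y$, and the other leaves it at $x$.
\item[(M2)] If $(\eta_a,\eta_b)=(1,0)$, then $(a,b)$ acts as $\tau_{ab}$ and $(b,a)$ acts as the identity. If $\eta_a=\eta_b$, both jumps fix $\eta$. One of them takes a mark at $a$ to $b$, and the other takes a mark at $b$ to $a$.
\item[(M3)] If $x\in e$ and $e\eta\ne\eta$, then $e(\eta^x)=\eta^x$.
\end{itemize}

\subsection{Step 1: regularity of the steady state}

A positive function or measure $g$ on $\Omega$ is called \emph{$R$-regular} if $g(\eta^x)\le e^Rg(\eta)$ for all $\eta$ and $x$. If $f$ is $R$-regular then so is $P_tf$, as one sees by applying the same moves to $\eta$ and $\eta^x$.

\begin{proposition}\label{preg}
The measure $\pi$ is $R_0$-regular, with $R_0$ depending only on $K$.
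\end{proposition}

Apart from stationarity, this is all we shall know about $\pi$. For bounded $L$ it makes $\pi$ comparable to the uniform measure, and \eqref{glauber} follows by comparison \cite[Section 3]{DS1}. In proving \eqref{glauber} we therefore assume $L\ge8K^2$.

\subsection{Step 2: moving particles under a regular measure}

For a probability $\nu$ on $\Omega$ and a function $w$ of marked configurations, put
\[
\|w\|_\nu^2=\sum_x\nu[w(\cdot,x)^2],\qquad\TT_{ab}(w)=\|w\circ\tau_{ab}-w\|_\nu^2,\qquad
\widehat\EE_\nu(w)=\sum_ec_e\|w\circ e-w\|_\nu^2 .
\]

\begin{proposition}\label{pmove}
Let $\nu$ be $R$-regular and let $z_0,\dots,z_n$ be distinct sites. Then
\[
\TT_{z_0z_n}(w)\le Cn\sum_{i=1}^n\TT_{z_{i-1}z_i}(w).
\]
\end{proposition}

Such moving particle lemmas are known for Gibbs measures \cite{SY} and for inhomogeneous product measures \cite{Q}. Here no structure is assumed beyond regularity.

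\begin{corollary}\label{cmove}
(a) $\GG(u)\le CL^2\EE(u)$ for every $u:\Omega\to\mathbb R$.

(b) Let $\nu$ be $R$-regular and $\epsilon>0$. There is $C_\epsilon=C_\epsilon(d,K,R)$ such that, for all $w\ge0$,
\[
\|w\|_\nu^2\le\epsilon L^2\,\widehat\EE_\nu(w)+C_\epsilon L^{-d}\,\nu\Big[\Big(\sum_xw(\cdot,x)\Big)^2\Big].
\]
\end{corollary}

By part (a), it remains to prove \eqref{glauber}.

\subsection{Step 3: dissipation along a second class particle}

Let $F=P_tf$ and define, as functions of $t$ and $\eta$,
\[
r_e=\frac{F(e\eta)}{F(\eta)},\qquad Y_x=\frac{F(\eta^x)}{F(\eta)},\qquad Y_x^e=\frac{F(e(\eta^x))}{F(e\eta)} .
\]
Thus $Y^e_x$ is the value of $Y$ at $e(\eta,x)$, with $Y=1$ at $\dagger$. By (M3),
\begin{equation}\label{key}
Y_x^e=Y_x/r_e\qquad\text{if $x\in e$ and $e\eta\ne\eta$.}
\end{equation}
For a differentiable function $\psi$, let $\B_\psi(Y,Y')=\psi(Y')-\psi(Y)-\psi'(Y)(Y'-Y)$. We use
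\[
\chi(Y)=\frac{(1-Y)^2}{1\vee Y},\qquad\text{for which}\quad\chi''(Y)=2(1\wedge Y^{-3}),
\]
and we set
\[
J(t)=\sum_x\pi[F\chi(Y_x)],\qquad\mathsf d=\sum_x\sum_ec_er_e\,\B_\chi(Y_x,Y_x^e),\qquad D(t)=\pi[F\,\mathsf d].
\]
Note that $J(0)\le4\GG(\sqrt f)$.

For every $M\ge1$ there is $c_M>0$ such that
\begin{align}
r\,\B_\chi(Y,Y/r)&\ge c_M(\sqrt r-1)^2&&\text{if }Y\in[M^{-1},M],\label{B1}\\
\B_\chi(Y,Y/r)&\ge c_M&&\text{if }Y/r\in[M^{-1},M]\text{ and }r\notin[\tfrac12,2].\label{B2}
\end{align}
For $r\in[\frac12,2]$, \eqref{B1} follows from the lower bound on $\chi''$. For other $r$, convexity in the second variable gives $\B_\chi(Y,Y/r)\ge c_M|1/r-1|$, which implies \eqref{B1}. Inequality \eqref{B2} holds because $\B_\chi(Y,Y')$ increases as $Y$ moves away from $Y'$.

\begin{proposition}\label{pdiss}
For every $f$ and all $t,T\ge0$,
\[
J(t)\le Ce^{Ct/L^2}\GG(\sqrt f),\qquad\int_0^TD(t)\,dt\le C\GG(\sqrt f)+\frac C{L^2}\int_0^TJ(t)\,dt .
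\]
\end{proposition}

Differentiating a gradient functional along the semigroup is the idea of Bakry and \'Emery \cite{BE}. Discrete versions for reversible chains are in \cite{CDP,Co}, the latter based on couplings.

\subsection{Step 4: the inequality for regular functions}

The growth rate in Proposition \ref{pdiss} is not small when the field is strong. The next result is the reason why no small parameter is needed.

\begin{proposition}\label{pdecay}
If $f$ is $R$-regular, then $J(t)\le Ce^{-ct/L^2}J(0)$.
\end{proposition}

Let $\Psi(r)=r\log r-r+1$. By stationarity, $-\frac d{dt}\ent_\pi(P_tf)=\sum_ec_e\pi[F\Psi(r_e)]$. If $f$ is $R$-regular, then $r_e$ and $Y_x$ lie in $[e^{-2R},e^{2R}]$. By \eqref{key} and \eqref{B1}, the last sum is then at most $CD(t)$. Integrating over $t\ge0$ and using Propositions \ref{pdiss} and \ref{pdecay}, we obtain
\begin{equation}\label{restricted}
\ent_\pi(f)\le C\,\GG(\sqrt f)\qquad\text{for all $R$-regular $f$, with }C=C(d,K,R).
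\end{equation}

\subsection{Step 5: general functions}

Reduction to regular functions is a known device \cite{STY}. There the regularity parameter grows with the number of sites, which we cannot afford. We use instead the following two statements.

\begin{proposition}\label{papprox}
There is $R_1=R_1(K)$ such that for every $f$ there is an $R_1$-regular function $h$ with $\pi[h]=1$ and
\[
\ent_\pi(f)\le\pi[f\log h]+C\GG(\sqrt f).
\]
\end{proposition}

\begin{proposition}\label{pcouple}
If $g$ is $R$-regular and $T\le AL^2$, then for every $f$
\[
\pi[f\log g]\le\pi[P_Tf\,\log P_Tg]+C\GG(\sqrt f).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Take $h$ from Proposition \ref{papprox} and let $g_t=P_t\sqrt h$. For $q\in[2,4]$ the function $g_t^q$ is $2R_1$-regular. By \eqref{restricted} and Corollary \ref{cmove}(a),
\[
\ent_\pi(g_t^q)\le T\,\EE(g_t^{q/2}),\qquad T:=C_1L^2,
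\]
with $C_1=C_1(d,K)$. We now use Gross's argument. Convexity gives $\LL g^{q/2}\ge\frac q2g^{q/2-1}\LL g$ for positive $g$, hence $\pi[g^{q-1}\LL g]\le-\frac2q\EE(g^{q/2})$. With $q=2+2t/T$ and $t\le T$,
\[
\pi[g_t^q]\,\frac d{dt}\log\|g_t\|_{L^q(\pi)}=\frac2{Tq^2}\ent_\pi(g_t^q)+\pi[g_t^{q-1}\LL g_t]\le0 .
\]
So $\pi[g_T^4]\le1$, and the entropy inequality gives
\[
\pi[P_Tf\log g_T^4]\le\ent_\pi(P_Tf)\le\ent_\pi(f).
\]
By Proposition \ref{papprox}, and Proposition \ref{pcouple} applied to $g=\sqrt h$,
\[
\ent_\pi(f)\le2\pi[P_Tf\log g_T]+C\GG(\sqrt f)\le\tfrac12\ent_\pi(f)+C\GG(\sqrt f).
\]
This proves \eqref{glauber}, and \eqref{kawasaki} follows from Corollary \ref{cmove}(a).
\end{proof}

\section{A maximum principle: proof of Proposition \ref{preg}}

Put $\varphi(\eta)=\pi(\eta)\prod_xm_x^{-\eta_x}$ and $p^*(a,b)=p(b,a)m_b/m_a$. By (P), $p^*-p$ is antisymmetric, so that
\[
\sum_{(a,b)}(p^*-p)(a,b)\,\eta_a(1-\eta_b)=\sum_av_a\eta_a .
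\]
With $k_a(\eta)=\alpha_a(1-\eta_a)+\beta_a\eta_a$, the stationarity of $\pi$ therefore reads
\begin{multline}\label{stat}
0=\sum_{e=(a,b)}p^*(a,b)[\varphi(e\eta)-\varphi(\eta)]+\varphi(\eta)\sum_av_a\eta_a\\
+\sum_a\big[k_a(\eta^a)m_a^{1-2\eta_a}\varphi(\eta^a)-k_a(\eta)\varphi(\eta)\big].
\end{multline}

Consider the marked configurations $(\xi,x)$ with $\xi_x=0$. This set is preserved by jumps. Let $\lambda$ be the maximum of $\varphi(\xi^x)/\varphi(\xi)$ over it, and let $U(\xi,x)=\lambda\varphi(\xi)-\varphi(\xi^x)\ge0$. At a zero $(\xi,x)$ of $U$, subtract \eqref{stat} at $\xi^x$ from $\lambda$ times \eqref{stat} at $\xi$. The result is
\begin{multline}\label{maxp}
0=\sum_{e=(a,b)}p^*(a,b)\,U(e(\xi,x))+\sum_{a\ne x}k_a(\xi^a)m_a^{1-2\xi_a}U(\xi^a,x)\\
+\varphi(\xi)\big[(\lambda+m_x^{-1})(\lambda m_x\beta_x-\alpha_x)-\lambda v_x\big].
\end{multline}

Suppose $\lambda>K^2(K+1)$. Then $\lambda m_x\beta_x-\alpha_x\ge K\alpha_x\ge|v_x|$. So the last bracket is nonnegative, and it is positive if $\alpha_x>0$. All terms in \eqref{maxp} must then vanish. This means that the zero set of $U$ is preserved by jumps, and contains no mark with $\alpha_x>0$. But by (M1), jumps can take the mark to the face $\{x_1=1\}$. This contradiction shows that $\lambda\le K^2(K+1)$.

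Now let $\lambda$ be the minimum of the same ratio, so that $U\le0$. If $\lambda<1/(2K^2)$, the bracket is at most $(\lambda K-1/(2K))\alpha_x$, and the same argument gives a contradiction. Since $\pi(\xi^x)/\pi(\xi)=m_x\varphi(\xi^x)/\varphi(\xi)$, the proposition follows. \qed

\section{Moving particles: proofs of Proposition \ref{pmove} and Corollary \ref{cmove}}

The usual way of writing a long exchange as a product of short ones shifts all the intermediate sites. This may change $\nu$ by a factor $e^{Rn}$. We use products whose intermediate configurations differ from the initial one in at most six sites.

\begin{proof}[Proof of Proposition \ref{pmove}]
Rename the sites $z_0,\dots,z_n$ as $0,\dots,n$. For a function $h$ of marked configurations write $\mu[h]=\sum_x\nu[h(\cdot,x)]$.

\medskip\noindent\textbf{Step 1: a polynomial bound.}
An exchange changes $\nu$ by a factor at most $e^{2R}$. So the identity $\tau_{ij}=\tau_{ik}\tau_{kj}\tau_{ik}$ gives $\TT_{ij}\le C(\TT_{ik}+\TT_{kj})$. By bisection, there is $\kappa=\kappa(R)$ such that
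\begin{equation}\label{poly}
\TT_{ij}\le(j-i)^\kappa\sum_{i<k\le j}\TT_{k-1,k}\qquad(i<j).
\end{equation}
We may therefore assume that $n$ is large. Let $\ell=\lceil\log^2n\rceil$, and split $\{1,\dots,n-1\}$ into intervals, called \emph{blocks}, of sizes between $\ell$ and $2\ell$. For a block $B$ put $\cS_B(h)=\sum_{\{i-1,i\}\subset B}\TT_{i-1,i}(h)$, and let $\cS=\sum_B\cS_B$.

\medskip\noindent\textbf{Step 2: an estimate in one block.}
Fix $\theta\in(0,1)$ and let $\gamma=\theta e^{-2R}/64$. Let $\sigma\in\{0,1\}$ and $I\subset B'\subset B$, with $1\le|I|\le\theta\ell/2$. Let $\Theta:\Omega\to[0,1]$ be invariant under exchanges within $B'$, and zero unless $B'$ has at least $\theta\ell$ sites of value $\sigma$. Let $N$ be the number of sites of value $\sigma$ in $I$. We claim that, for every $h$,
\begin{equation}\label{hardy}
\mu[h^2\Theta;N\le\gamma|I|]\le4\cdot2^{-\gamma|I|}\mu[h^2\Theta]+C_\theta\,\ell^{\kappa+1}\cS_B(h).
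\end{equation}

Put $a_s=\mu[h^2\Theta;N=s]$. A configuration with $\Theta>0$ and $N=s$ admits at least $(|I|-s)\theta\ell/2$ exchanges between $I$ and $B'\setminus I$ that increase $N$. A configuration with $N=s+1$ is reached by at most $2\ell(s+1)$ such exchanges. Using $h^2\le2(h\circ\tau_{ij})^2+2(h\circ\tau_{ij}-h)^2$ and \eqref{poly}, we get
\[
\tfrac12(|I|-s)\theta\ell\,a_s\le4e^{2R}\ell(s+1)\,a_{s+1}+4\ell|I|(2\ell)^\kappa\cS_B(h).
\]
Hence $a_s\le\frac12a_{s+1}+C_\theta\ell^\kappa\cS_B(h)$ whenever $s+1\le2\gamma|I|$. Iterating up to $\lfloor2\gamma|I|\rfloor$ and summing over $s\le\gamma|I|$ proves \eqref{hardy}.

\medskip\noindent\textbf{Step 3: relays.}
The \emph{color} of a block is the majority value among its odd sites, with $0$ in case of a tie. An even site of a block is a \emph{relay} if its value equals the color of the block.

A block of color $\sigma$ has at least $\ell/5$ sites of value $\sigma$. Apply \eqref{hardy} with $\Theta$ the indicator of the latter event, $\theta=1/5$, $B'=B$, and $I$ a set of $\lfloor\ell/10\rfloor$ even sites. We find a constant $\theta_1\in(0,1)$ such that the event $G$ that every block has at least $\theta_1\ell$ relays satisfies
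\begin{equation}\label{good}
\mu[h^2;G^c]\le Cne^{-c\ell}\mu[h^2]+C\ell^{\kappa+1}\cS(h).
\end{equation}

The relays and the sites $0,n$ will be called \emph{stops}. For $1\le i\le n$, let $g_i$ be the distance between the last stop $<i$ and the first stop $\ge i$. On $G$ we have $g_i\le4\ell$, and an interval without stops meets at most two blocks.

Suppose that $G$ occurs and $g_i\ge k$, where $k\le4\ell$ exceeds a suitable constant. Then, within distance $k$ of $i$, some block $B$ contains a set $I$ of $\lfloor\theta_1k/8\rfloor$ consecutive even sites with no relay. There are at most $2k+1$ choices of $I$.

Let $\Theta:\Omega\to[0,1]$ depend only on the odd sites of the blocks. Apply \eqref{hardy} with $\theta=\theta_1$ and $B'$ the set of even sites of $B$. As weight, use $\Theta$ times the indicator that $B$ has color $\sigma$ and at least $\theta_1\ell$ relays. Summing over $I$ and $\sigma$ gives
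\[
\mu[h^2\Theta;G,\ g_i\ge k]\le Cke^{-ck}\mu[h^2\Theta]+C\ell^{\kappa+2}\sum_{B:\,\mathrm{dist}(B,i)\le4\ell}\cS_B(h).
\]
Multiplying by $k^{\kappa+7}$ and summing over $k$, we obtain
\begin{equation}\label{gaps}
\mu[h^2\Theta\,g_i^{\kappa+7};G]\le C\mu[h^2\Theta]+C\ell^C\sum_{B:\,\mathrm{dist}(B,i)\le4\ell}\cS_B(h).
\end{equation}

\medskip\noindent\textbf{Step 4: the product.}
Let $\eta\in G$, and let $0=y_0<\dots<y_q=n$ consist of $0$, $n$ and the relays of value $0$. Write
\[
\tau_{0n}=\tau_{y_0y_1}\tau_{y_1y_2}\cdots\tau_{y_{q-1}y_q}\cdots\tau_{y_1y_2}\tau_{y_0y_1}.
\]
Expand each factor $\tau_{y_{j-1}y_j}$ in the same way through the relays between $y_{j-1}$ and $y_j$, which all have value $1$. We get a word whose letters are exchanges $\tau_{uu'}$ of consecutive stops $u<u'$. Each letter occurs at most four times.

In each expansion the interior stops have equal values. So the configuration just before a letter $\tau_{uu'}$ coming from $\tau_{y_{j-1}y_j}$ agrees with $\eta$ outside
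\begin{equation}\label{six}
\{0,\ n,\ y_{j-1},\ y_j,\ u,\ u'\}.
\end{equation}
In particular, the colors of the blocks never change.

Call the letter \emph{simple} if $(u,u')=(y_{j-1},y_j)$, and in that case put $k_1=k_2=1$. Otherwise, the stops strictly between $y_{j-1}$ and $y_j$ are the relays of a maximal run $[i_-,i_+)$ of blocks of color $1$. This run is determined by $u$, $u'$ and the colors. We then put
\[
k_1=i_--y_{j-1}\le g_{i_-},\qquad k_2=y_j-i_++1\le g_{i_+}.
\]
Give the letter the weight $W=(u'-u)^{\kappa+3}k_1^2k_2^2$, and let $\RR(\eta)$ be the total weight of the word. Since $W\le(u'-u)^{\kappa+7}+k_1^{\kappa+7}+k_2^{\kappa+7}$ and $u'-u=g_{u'}$, we have
\[
\RR\le C\sum_{i=1}^n\Theta_i\,g_i^{\kappa+7}.
\]
Here $\Theta_i=1+i_+-i_-$ if $i\in\{i_-,i_+\}$ for some maximal run, and $\Theta_i=1$ otherwise. The $\Theta_i$ depend only on the colors, and they satisfy $\Theta_i\le n$ and $\sum_i\Theta_i\le3n$. Applying \eqref{gaps} to $\Theta_i/n$ and summing over $i$ gives
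\begin{equation}\label{resist}
\mu[h^2\RR;G]\le Cn\,\mu[h^2]+Cn\,\ell^C\cS(h).
\end{equation}

Now take $h=w\circ\tau_{0n}-w$, and let $U=\sum_{i=1}^n\TT_{i-1,i}(w)$. By the Cauchy--Schwarz inequality, on $G$,
\[
\frac{h^2}{\RR}\le\sum_{\text{letters}}W^{-1}\big(w(\tau_{uu'}\zeta)-w(\zeta)\big)^2,
\]
where $\zeta$ is the marked configuration just before the letter. Suppose we are given $\zeta,u,u',k_1,k_2$, and whether the letter is simple. These data determine the set \eqref{six}, so there are at most $2^6$ choices for $\eta$. For each of them there are at most four occurrences of the letter, and each occurrence determines the initial mark. The $\nu$-weights of $\eta$ and $\zeta$ differ by a factor at most $e^{6R}$. Summing over $k_1,k_2$ and using \eqref{poly},
\begin{equation}\label{flow}
\mu[h^2/\RR;G]\le C\sum_{u<u'}(u'-u)^{-\kappa-3}\,\TT_{uu'}(w)\le CU.
\end{equation}

\medskip\noindent\textbf{Conclusion.}
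Exchanges inside a block commute with $\tau_{0n}$, so $\cS(h)\le CU$. On $G$ we have $1\le\RR/(an)+an/\RR$ for every $a>0$. By \eqref{good}, \eqref{resist} and \eqref{flow}, for $a\ge1$,
\[
\mu[h^2]\le C\big(ne^{-c\ell}+a^{-1}\big)\mu[h^2]+C(\ell^C+an)\,U .
\]
Choose $a$ to be a large constant. For large $n$ the first term is absorbed in the left side, and $\mu[h^2]\le CnU$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cmove}]
For $z\in\La$ let $\bar z=(1,z_2,\dots,z_d)$. The flip at $z$ is obtained by applying $\tau_{\bar zz}$, flipping at $\bar z$, and applying $\tau_{\bar zz}$ again. We use Proposition \ref{pmove} on the segment from $\bar z$ to $z$. Each bond, and each site of the face, is used by at most $L$ sites $z$. For a function $u$ that does not depend on the mark, and $\nu=\pi$, this gives
\[
\GG(u)\le CL^2\sum_{|a-b|=1}\pi\big[(u(\eta^{ab})-u(\eta))^2\big]+CL\sum_{z:\,z_1=1}\pi\big[(u(\eta^z)-u(\eta))^2\big].
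\]
By (W) and (R), this proves (a).

By (M2), $\sum_{|a-b|=1}\TT_{ab}(w)\le C\widehat\EE_\nu(w)$. Also, $\tau_{\bar zz}$ takes a mark different from $z$ to a mark different from $\bar z$. So the same argument gives
\begin{equation}\label{flipmark}
\sum_z\sum_{x\ne z}\nu\big[(w(\eta^z,x)-w(\eta,x))^2\big]\le CL^2\widehat\EE_\nu(w).
\end{equation}
For $z\ne x$, flipping $z$ when $\eta_z\ne\eta_x$ shows that
\[
\nu[w(\eta,x)^2]\le C\nu[w(\eta,x)^2;\eta_z=\eta_x]+2\nu\big[(w(\eta^z,x)-w(\eta,x))^2\big].
\]
For $z=x$ this holds without the last term. When $\eta_z=\eta_x$ we have $\tau_{xz}(\eta,x)=(\eta,z)$, and
\[
w(\eta,x)^2\le(w(\eta,z)-w(\eta,x))^2+2w(\eta,x)w(\eta,z).
\]

Let $\delta\in(0,1)$ and $\ell=\lceil\delta L\rceil$. Partition $\La$ into boxes $Q$ with sides between $\ell$ and $2\ell$. Average the last two inequalities over $z$ in the box of $x$, sum over $x$, and use \eqref{flipmark}:
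\[
\|w\|_\nu^2\le C\ell^{-d}\Big\{\sum_Q\sum_{x,z\in Q}\TT_{xz}(w)+\nu\Big[\Big(\sum_xw(\cdot,x)\Big)^2\Big]+L^2\widehat\EE_\nu(w)\Big\}.
\]
Join $x$ to $z$ by adjusting one coordinate at a time. These paths have length at most $C\ell$, and each bond lies on at most $C\ell^{d+1}$ of them. By Proposition \ref{pmove}, the double sum is at most $C\ell^{d+2}\widehat\EE_\nu(w)$. Hence the coefficient of $\widehat\EE_\nu(w)$ is at most $C(\ell^2+L^2\ell^{-d})$. This is below $\epsilon L^2$ if $\delta$ is small and then $L$ is large. For the remaining bounded values of $L$, (b) follows from $\sum_xw^2\le(\sum_xw)^2$.
\end{proof}

\section{Dissipation: proof of Proposition \ref{pdiss}}

Jumps almost permute the possible positions of the mark. Precisely, fix $\eta$ and rates $q_e\ge0$ such that $q_e=c_e$ whenever $e\eta=\eta$. Then, for every function $h\ge0$ of marked configurations,
\begin{equation}\label{count}
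\sum_eq_e\sum_x\big[h(e(\eta,x))-h(e\eta,x)\big]\le\frac KL\sum_{\{a,b\}:\ a\sim b,\ \eta_a=\eta_b}|h(\eta,a)-h(\eta,b)| .
\end{equation}
Indeed, a reservoir move gives a nonpositive contribution. By (M2), a jump across a bond with $\eta_a\ne\eta_b$ gives zero. The two jumps across a bond with $\eta_a=\eta_b$ give together $\pm(p(a,b)-p(b,a))(h(\eta,a)-h(\eta,b))$.

From $\partial_tF=\LL F$ we compute
\begin{equation}\label{Yeq}
\partial_tY_x=\sum_ec_er_e(Y_x^e-Y_x).
\end{equation}
Let $\chi_0(Y)=(1-Y)_+^2$, and define $J_0,D_0$ like $J,D$, with $\chi_0$ in place of $\chi$. The function $h(\eta,x)=F\chi_0(Y_x)$ vanishes at $\dagger$, and by \eqref{Yeq}
\[
\partial_th(\eta,x)=\sum_ec_e\big[h(e(\eta,x))-h(\eta,x)\big]-F\sum_ec_er_e\B_{\chi_0}(Y_x,Y_x^e).
\]
Sum over $x$ and integrate with respect to $\pi$. By stationarity, $\pi[\LL\sum_xh(\cdot,x)]=0$. So \eqref{count} gives, with $y_x=(1-Y_x)_+$,
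\[
J_0'\le-D_0+\frac KL\,\pi\Big[F\sum_{\{a,b\}:\ a\sim b,\ \eta_a=\eta_b}|y_a-y_b|\,(y_a+y_b)\Big].
\]
Convexity of $(1-Y)_+$ implies $\B_{\chi_0}(Y_a,Y_b)\ge(y_a-y_b)^2$. By (M2), each bond in the last sum therefore contributes at least $K^{-1}F(y_a-y_b)^2$ to the integrand of $D_0$. Young's inequality yields
\begin{equation}\label{J0}
J_0'\le-\tfrac12D_0+CL^{-2}J_0 .
\end{equation}

Finally, $\chi=\chi_0+\chi_1$ with $\chi_1(Y)=Y\chi_0(1/Y)$, and a direct computation gives
\[
\B_{\chi_1}(Y,Y')=Y'\,\B_{\chi_0}(1/Y,1/Y').
\]
So the terms of $J$ and $D$ coming from $\chi_1$ at $(\eta,x)$ equal those coming from $\chi_0$ at $(\eta^x,x)$, up to the factor $\pi(\eta)/\pi(\eta^x)$. By Proposition \ref{preg}, $J_0\le J\le CJ_0$ and $D\le CD_0$. Both assertions now follow from \eqref{J0} and $J(0)\le4\GG(\sqrt f)$. \qed

\section{Decay estimates: proof of Proposition \ref{pdecay}}

Fix $T>0$, and weight the stationary process on $[0,T]$ by $f(\eta_T)$. This is the entropy-minimizing process of F\"ollmer; see \cite{Le} for its use in functional inequalities. It is a Markov process in which the move $e$ occurs at time $s$ with rate $c_er_e$. Here, and in the rest of the paper, $r_e$ and $Y_x$ at time $s$ are computed from $F=P_{T-s}f$. The law of $\eta_s$ is $\nu_s=(P_{T-s}f)\,\pi$.

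In this section $f$ is $R$-regular, so that $\nu_s$ is $(R+R_0)$-regular. We apply the same moves, including those that fix $\eta_s$, to a marked configuration $(\eta_s,X_s)$. The process $\eta_s$ continues after the mark is killed. By \eqref{Yeq}, $Y_{X_s}$ is a martingale, if we set it equal to $1$ after the killing. It takes values in $[e^{-R},e^R]$.

\subsection{The lifetime of the mark}

\begin{lemma}\label{life}
From any marked configuration at time $0$, the probability that the mark is alive at time $s\le T$ is at most $Ce^{-cs/L^2}$.
\end{lemma}

\begin{proof}
By the Markov property, it is enough to bound by $CL^2$ the expected time that the mark spends alive in $[s_0,T]$, from any state at any time $s_0$.

The expected quadratic variation of $Y_{X_s}$ is at most $e^{2R}$. By \eqref{key}, this bounds the total effect of the weighting on the moves next to the mark:
\begin{equation}\label{QV}
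\E\int_{s_0}^T\mathbf 1_{\{\text{alive}\}}\sum_{e\ni X_s}c_e(r_e-1)^2\,ds\le C.
\end{equation}

We next construct a Lyapunov function. Let $\bar p(x,y)=\frac12(p(x,y)+p(y,x))$ and
\[
\mathcal Ag(x)=\sum_{y\sim x}\bar p(x,y)(g(y)-g(x))-(\alpha_x+\beta_x)g(x).
\]
By (W), (R), and the Cauchy--Schwarz inequality along lines in the first coordinate direction,
\[
\langle g,-\mathcal Ag\rangle_{\ell^2(\La)}\ge c\,\mathcal Q(g),\qquad\mathcal Q(g):=\sum_{|x-y|=1}(g(x)-g(y))^2+L^{-2}\|g\|_2^2 .
\]
So $\|e^{t\mathcal A}\|_{2\to2}\le e^{-ct/L^2}$. The Nash inequality for the box, $\|g\|_2^{2+4/d}\le C\mathcal Q(g)\|g\|_1^{4/d}$, gives also $\|e^{t\mathcal A}\|_{2\to\infty}\le Ct^{-d/4}$; see \cite{DS2}. Hence $e^{t\mathcal A}1\le Ce^{-ct/L^2}$, and the solution of $\mathcal A\phi=-L^{-2}$ satisfies $0\le\phi\le C$. We set $\phi(\dagger)=0$.

Let $a=2K^6+1$ and $\psi=1-e^{-a\phi}$. Suppose the mark is at $x$. The sums below run over the moves that displace or kill it. Let $\delta_e$ be the increment of $\phi$ under such a move, and let $z_e=1-e^{-a\delta_e}$. The drift of $\psi(X_s)$ is $e^{-a\phi(x)}\sum c_er_ez_e$.

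Put $\bar c_e=\bar p(x,y)$ for the jump that takes the mark to $y$, and $\bar c_e=c_e$ for reservoir moves. By (M1), $\sum\bar c_e\delta_e=-L^{-2}$. Let $\omega(z)=z^2\wedge|z|$. Since $-\log(1-z)\ge z+\frac14\omega(z)$ for $z<1$,
\[
\sum\bar c_ez_e\le-aL^{-2}-\tfrac14\sum\bar c_e\,\omega(z_e).
\]
For jumps, $|c_e-\bar c_e|\le\epsilon\bar c_e$ with $\epsilon=K^2/L\le\frac18$. Since $\epsilon|z|\le\frac18\omega(z)+2\epsilon^2$,
\[
\sum(c_e-\bar c_e)z_e\le\tfrac18\sum\bar c_e\,\omega(z_e)+2K^6L^{-2}.
\]
Since $|z_e|\le C$, we also have
\[
\sum c_e(r_e-1)z_e\le\tfrac18\sum\bar c_e\,\omega(z_e)+C\sum c_e(r_e-1)^2 .
\]
Adding these three bounds, the drift of $\psi(X_s)$ is at most $-cL^{-2}+C\sum_{e\ni X_s}c_e(r_e-1)^2$ while the mark is alive. As $0\le\psi\le1$, the required bound follows from \eqref{QV}.
\end{proof}

\subsection{The density of the mark}

We turn Lemma \ref{life} into an $L^2$ estimate by a Nash-type argument. Let $w_0\ge0$, and start the marked process from the measure $\nu_0(\eta)w_0(\eta,x)$. Write $\nu_s(\eta)w_s(\eta,x)$ for the resulting measure at time $s$, restricted to living marks. Let $M_s(\eta)=\sum_xw_s(\eta,x)$.

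For $g:\Omega\to[0,\infty)$, Lemma \ref{life} and two applications of the Cauchy--Schwarz inequality give
\[
\nu_s[gM_s]=\sum_{\eta,x}\nu_0(\eta)w_0(\eta,x)\,\E_{\eta,x}[g(\eta_s);\text{alive}]\le Ce^{-cs/L^2}\,\nu_0[M_0^2]^{1/2}\,\nu_s[g^2]^{1/2}.
\]
Taking $g=M_s$, we get
\begin{equation}\label{mass}
L^{-d}\nu_s[M_s^2]\le Ce^{-cs/L^2}\|w_0\|_{\nu_0}^2 .
\end{equation}

The forward equations for $\nu_sw_s$ and for $\nu_s$ give
\[
\frac d{ds}\|w_s\|^2_{\nu_s}=\nu_s\Big[\sum_ec_er_e\sum_x\Big\{w_s(e(\eta,x))^2-w_s(e\eta,x)^2-\big(w_s(e(\eta,x))-w_s(\eta,x)\big)^2\Big\}\Big].
\]
Apply \eqref{count} with $q_e=c_er_e$ and $h=w_s^2$, and then Young's inequality as in the proof of \eqref{J0}. Since $r_e\ge e^{-2R}$, we obtain
\[
\frac d{ds}\|w_s\|^2_{\nu_s}\le-c\,\widehat\EE_{\nu_s}(w_s)+CL^{-2}\|w_s\|^2_{\nu_s}.
\]
By Corollary \ref{cmove}(b), with $\epsilon$ a small enough constant, the right side is at most
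\[
-L^{-2}\|w_s\|_{\nu_s}^2+CL^{-2-d}\nu_s[M_s^2].
\]
Together with \eqref{mass}, this yields $\|w_T\|_{\nu_T}\le Ce^{-cT/L^2}\|w_0\|_{\nu_0}$.

Let $u_s(\eta,x)=|Y_x-1|$ at time $s$, and choose $w_0=u_0$. Since $u_s(\eta_s,X_s)$ is a submartingale that vanishes after the killing,
\[
\|u_0\|_{\nu_0}^2\le\sum_x\nu_T[w_T(\cdot,x)\,u_T(\cdot,x)]\le Ce^{-cT/L^2}\|u_0\|_{\nu_0}\|u_T\|_{\nu_T}.
\]
Finally, $J(T)\le\|u_0\|^2_{\nu_0}$ and $\|u_T\|^2_{\nu_T}\le e^RJ(0)$. This proves Proposition \ref{pdecay}. \qed

\section{General functions: proofs of Propositions \ref{papprox} and \ref{pcouple}}

\subsection{Regularization}

\begin{proof}[Proof of Proposition \ref{papprox}]
Let $\lambda=4e^{R_0}$. For a positive measure $\mu$ on $\Omega$, define
\[
\Delta_x(\mu)=\sum_\eta\big(\mu(\eta)-\lambda\mu(\eta^x)\big)_+,\qquad
S_x\mu(\eta)=\mathrm{median}\Big\{\frac{\sigma}{1+\lambda},\ \mu(\eta),\ \frac{\lambda\sigma}{1+\lambda}\Big\},
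\]
where $\sigma=\mu(\eta)+\mu(\eta^x)$. Thus $S_x$ moves just enough mass between $\eta$ and $\eta^x$ to achieve $\Delta_x(S_x\mu)=0$. The total mass moved is at most $\Delta_x(\mu)$.

The map $S_x$ is monotone and preserves total mass. As in \cite{CT}, summing the inequality $(S_x\mu-S_x\mu')_+\le S_x(\mu\vee\mu')-S_x\mu'$ gives
\[
\sum_\eta(S_x\mu-S_x\mu')_+\le\sum_\eta(\mu-\mu')_+ .
\]
Moreover, $S_x$ is positively homogeneous and commutes with the flip at any $y\ne x$. Taking $\mu'(\eta)=\lambda\mu(\eta^y)$, we find that $\Delta_y(S_x\mu)\le\Delta_y(\mu)$.

Let $\nu=f\pi$, and let $\tilde\nu$ be obtained from $\nu$ by applying each $S_x$ once, in any order. Then $\Delta_x(\tilde\nu)=0$ for all $x$, so $\tilde\nu$ is a $(\log\lambda)$-regular probability. The total mass moved is at most $\Delta:=\sum_x\Delta_x(\nu)$. Hence
\[
\tilde\nu[\log\tilde\nu]-\nu[\log\tilde\nu]\le\Delta\log\lambda .
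\]
Suppose one step changes a pair of masses $(a,b)$ into $(a',b')=(a-\epsilon,b+\epsilon)$, with $\epsilon>0$. Then $a'=\lambda b'$ and $a\le2a'$, so
\[
a\log a+b\log b-a'\log a'-b'\log b'=a\log\frac a{a'}+b\log\frac b{b'}+\epsilon\log\lambda\le(2+\log\lambda)\,\epsilon .
\]
Therefore $\nu[\log\nu]-\tilde\nu[\log\tilde\nu]\le(2+\log\lambda)\Delta$.

The function $h=\tilde\nu/\pi$ is $(R_0+\log\lambda)$-regular, and the two bounds above give
\[
\ent_\pi(f)-\pi[f\log h]=\nu[\log\nu]-\nu[\log\tilde\nu]\le C\Delta .
\]
If $\nu(\eta)>\lambda\nu(\eta^x)$, then $f(\eta)>4f(\eta^x)$, and so $f(\eta)\le4\big(\sqrt{f(\eta)}-\sqrt{f(\eta^x)}\big)^2$. Thus $\Delta\le4\GG(\sqrt f)$.
\end{proof}

\subsection{Coupling}

\begin{proof}[Proof of Proposition \ref{pcouple}]
Let $\eta_s$ be the weighted process of Section 7, now for a general $f$. We construct a second process $\xi_s$, with $\xi_0=\eta_0$, that follows the weighting only where its cost is controlled by $\mathsf d$.

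Given $s$ and $\eta=\eta_s$, call a move $e$ \emph{shared} if either $e\eta=\eta$, or else $r_e\in[\frac12,2]$ and $Y_x\in[\frac18,8]$ for some $x\in e$. A shared move is applied to both configurations at rate $c_er_e$. Any other move is applied to $\eta$ alone at rate $c_er_e$, and to $\xi$ alone at rate $c_e$. The quantities $r_e$, $Y_x$ and $\mathsf d$ are evaluated at $\eta$ unless another configuration is indicated. Note that $\E\,\mathsf d=D(T-s)$ at time $s$. By Proposition \ref{pdiss},
\begin{equation}\label{budget}
\sup_{t\le T}J(t)+\int_0^TD(t)\,dt\le C\GG(\sqrt f).
\end{equation}

\medskip\noindent\textbf{Step 1: the cost of $\xi$.}
Let $G_s=P_{T-s}g$ and $a_e=\log G_s(e\xi)-\log G_s(\xi)$. Put $\rho_e=r_e$ for shared moves and $\rho_e=1$ for the others. The drift of $\log G_s(\xi_s)$ is
\[
\sum_ec_e\big(\rho_ea_e-\exp(a_e)+1\big)\le\sum_ec_e\Psi(\rho_e)\le C\,\mathsf d,
\]
where the last inequality follows from \eqref{key} and \eqref{B1}. By \eqref{budget},
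\begin{equation}\label{cost}
\E\log g(\xi_T)\le\pi[P_Tf\log P_Tg]+C\GG(\sqrt f).
\end{equation}

\medskip\noindent\textbf{Step 2: the distance between $\eta$ and $\xi$.}
Let $Z=\{x:\eta_x\ne\xi_x\}$. Fix a $C^2$ function $\vartheta:(0,\infty)\to[0,1]$, supported in $[\frac14,4]$ and equal to $1$ on $[\frac12,2]$. Then $|\vartheta'|+|\vartheta''|\le C\chi''$, and consequently
\begin{equation}\label{theta}
|\B_\vartheta|\le C\B_\chi,\qquad(\vartheta(Y)-\vartheta(Y'))^2\le C\big(\B_\chi(Y,Y')+\B_\chi(Y',Y)\big).
\end{equation}
For the second inequality, note that the sum on the right equals $(Y-Y')(\chi'(Y)-\chi'(Y'))$. Define
\[
V=V(\eta,\xi)=\sum_{x\in Z}\vartheta(Y_x),\qquad V^e=\sum_{x\in Z}\vartheta(Y^e_x).
\]
Since $\chi\ge\frac14$ outside $[\frac12,2]$,
\begin{equation}\label{ZV}
\E|Z_s|\le\E V_s+4J(T-s).
\end{equation}
By \eqref{Yeq} and \eqref{theta}, the explicit time derivative of $V$ is at most $-\sum_ec_er_e(V^e-V)+C\mathsf d$. So the drift of $V$ is at most $C\mathsf d+\Sigma_1+\Sigma_2$, where
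\begin{align*}
\Sigma_1&=\sum_{e\text{ shared}}c_er_e\,[V(e\eta,e\xi)-V^e],\\
\Sigma_2&=\sum_{e\text{ not shared}}c_e\big\{r_e[V(e\eta,\xi)-V^e]+[V(\eta,e\xi)-V]\big\}.
\end{align*}
In each square bracket the sites $x\notin e$ cancel.

Consider $\Sigma_1$. A reservoir move removes its site from $Z$, so its bracket is nonpositive. If at most one site of a jump lies in $Z$, its bracket is zero by the definition of $Y_x^e$. Suppose both sites $a,b$ of a jump lie in $Z$. If $\eta_a\ne\eta_b$, the jump removes both from $Z$, and the bracket is nonpositive. If $\eta_a=\eta_b$, both jumps across the bond are shared, and they fix $\eta$ and $\xi$. By (M2), they contribute together at most
\[
\frac KL\,|\vartheta(Y_a)-\vartheta(Y_b)|\le(\vartheta(Y_a)-\vartheta(Y_b))^2+K^2L^{-2}.
\]
For such a bond, both $\B_\chi(Y_a,Y_b)$ and $\B_\chi(Y_b,Y_a)$ appear in $\mathsf d$, with coefficients at least $K^{-1}$. By \eqref{theta}, $\Sigma_1\le C\mathsf d+CL^{-2}|Z|$.

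Consider $\Sigma_2$. The term of a move $e$ is at most
\begin{equation}\label{unshared}
c_e\sum_{x\in e}\big\{r_e\,\vartheta(Y_x(e\eta))+\vartheta(Y_x)\big\}.
\end{equation}
Here $e\eta\neq\eta$. For a jump, the two numbers $Y_x(e\eta)$, $x\in e$, are the numbers $Y_x^e=Y_x/r_e$ in the opposite order. For a reservoir move, $Y_x=r_e$ and $Y_x^e=1$.

If $r_e\in[\frac12,2]$, then $Y_x\notin[\frac18,8]$ for all $x\in e$, because $e$ is not shared. So $e$ is a jump, and \eqref{unshared} vanishes. If $r_e\notin[\frac12,2]$, we apply \eqref{B2} to the first term of \eqref{unshared} and \eqref{B1} to the second. They bound \eqref{unshared} by $Cc_er_e\sum_{x\in e}\B_\chi(Y_x,Y_x^e)$. Hence $\Sigma_2\le C\mathsf d$.

We have shown that
\[
\frac d{ds}\E V_s\le CD(T-s)+CL^{-2}\,\E|Z_s|,\qquad V_0=0 .
\]
By \eqref{ZV}, \eqref{budget} and Gronwall's lemma, $\E|Z_T|\le C\GG(\sqrt f)$.

\medskip\noindent\textbf{Conclusion.}
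The law of $\eta_T$ is $f\pi$, and $g$ is $R$-regular. Therefore
\[
\pi[f\log g]=\E\log g(\eta_T)\le\E\log g(\xi_T)+R\,\E|Z_T|,
\]
and the proposition follows from \eqref{cost} and Step 2.
\end{proof}

\end{document}
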